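\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sL}{\mathsf L}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sT}{\mathsf T}

\begin{document}

\title[Exact cloaking in an infinite slab]{Exact cloaking and inverse scattering at a fixed frequency in an infinite slab}
\author{Claude}
\date{Autonomous unpublished manuscript}

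\begin{abstract}
We study scattering at one frequency for the Schr\"odinger operator in an infinite slab in $\R^n$, $n\ge3$. We prove that every bounded real potential with compact support can be made exactly invisible, for all propagating modes and all directions, by adding a smooth real potential in a thin surrounding shell. It can also be given the scattering matrix of any other such potential. No symmetry or smallness is assumed. Thus, unlike in the whole space, the scattering matrix says nothing about the potential on any given bounded set.

We also characterize the scattering matrices of compactly supported potentials: unitarity, reciprocity and a bound of Paley--Wiener type are necessary and sufficient.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Our goal is to decide what the scattering matrix at a single frequency reveals about a potential in an infinite slab, and to describe all scattering matrices that occur.

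Let $n\ge3$, $L>0$, and
\[
\Sigma=\{x=(x',x_n)\in\R^{n-1}\times\R:0<x_n<L\},\quad \Sigma_R=\{x\in\Sigma:|x'|<R\}.
\]
On each boundary hyperplane we impose either the Dirichlet or the Neumann condition. Let $\mu_1<\mu_2<\dots$ be the eigenvalues of $-d^2/dx_n^2$ with these conditions, and let $\varphi_l$ be real orthonormal eigenfunctions. We fix $k>0$ with
\[
\mu_{l_0}<k^2<\mu_{l_0+1}\quad\text{for some }l_0\ge1,
\]
and set $P=-\Delta-k^2$ and $k_l=(k^2-\mu_l)^{1/2}$, $l\le l_0$. The first $l_0$ modes propagate and the others are evanescent. By a \emph{potential} we mean a real function $q\in L^\infty(\Sigma)$ with bounded support.

The incident waves are
\[
F^*g(x)=\sum_{l=1}^{l_0}c_l\varphi_l(x_n)\int_{S^{n-2}}e^{ik_l\theta\cdot x'}g_l(\theta)\,d\theta,\quad g\in\mathfrak h=L^2(S^{n-2},\C^{l_0}),
\]
where $c_l^2=\frac\pi2(2\pi)^{1-n}k_l^{n-3}$. The adjoint $F$ acts on functions with bounded support. If $G^+$ is the outgoing Green operator of $P$ in $\Sigma$, then $\Im G^+=F^*F$. The total field $U$ solves $U=F^*g-G^+(qU)$, and we define
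\[
A_qg=F(qU),\qquad S_q=I-2iA_q .
\]
Up to constants, $A_qg$ consists of the far field patterns of the propagating modes of the scattered wave. The \emph{scattering matrix} $S_q$ is well defined for every potential, see Appendix A. We call $q$ \emph{invisible} if $S_q=I$. By Rellich's theorem, all scattered waves then decay exponentially.

The inverse problem asks whether $S_q$ determines $q$. Our first result gives a negative answer for every potential.

\begin{thm}\label{thm1}
Let $0<R<R'$ and $\gamma>0$, and let $q_0$ and $q_*$ be potentials vanishing outside $\Sigma_R$. There is a real $w\in C_0^\infty(\R^n)$ such that
\begin{equation}\label{eq_w}
\supp w\subset\{x\in\overline\Sigma:R<|x'|<R'\},\qquad w\le\gamma,
\end{equation}
and $S_{q_0+w}=S_{q_*}$. In particular, taking $q_*=0$, we can make $q_0+w$ invisible.
\end{thm}

The cloak $w$ depends on $q_0$ and on $k$. In acoustic terms, it is a smooth lossless isotropic medium with refractive index $1-w/k^2$, which is positive when $\gamma<k^2$.

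Theorem \ref{thm1} follows from a description of all scattering matrices. Let $\cC g(\theta)=\overline{g(-\theta)}$, so that $F^*\cC g=\overline{F^*g}$. Consider the following conditions on an operator $S=I-2iA$ on $\mathfrak h$:
\begin{itemize}
\item[(i)] $S$ is unitary;
\item[(ii)] $S^*=\cC S\cC$;
\item[(iii)$_R$] $|(Ag,h)|\le C\|F^*g\|_{L^2(\Sigma_R)}\|F^*h\|_{L^2(\Sigma_R)}$ for some $C$ and all $g,h$.
\end{itemize}
Condition (ii) is reciprocity. By the power series of the Bessel functions, (iii)$_R$ holds for some $R$ exactly when the matrix elements of $A$ between normalized spherical harmonics of degrees $m$ and $m'$ are bounded by $C^{1+m+m'}/(m!\,m'!)$.

\begin{thm}\label{thm2}
If a potential $q$ vanishes outside $\Sigma_R$, then $S_q$ satisfies \emph{(i)}, \emph{(ii)} and \emph{(iii)}$_R$. Conversely, let $S$ satisfy these conditions, let $q_0$ be any potential vanishing outside $\Sigma_R$, and let $R'>R$ and $\gamma>0$. Then $S_{q_0+w}=S$ for some real $w\in C_0^\infty(\R^n)$ satisfying \eqref{eq_w}.
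\end{thm}

Uniqueness also fails locally.

\begin{thm}\label{thm3}
In Theorem \emph{\ref{thm1}}, assume that $k^2$ is not an eigenvalue of $-\Delta+q_*$, and let $s\in\mathbb N$. If $\|q_0-q_*\|_{L^\infty}$ is small enough, then $w$ can be chosen with $\|w\|_{C^s}\le\gamma$. In particular, there are nonzero invisible potentials in $C_0^\infty$ with arbitrarily small $C^s$ norm.
\end{thm}

The proofs exploit a difference of dimensions. Up to angular degree $N$, there are about $N^{n-2}$ propagating waves, while there are about $N^{n-1}$ multipoles of order at most $N$ at a point. We first use small resonators to make the error small. We then remove it by an infinite sequence of ever weaker scatterers, placed on cylinders which accumulate inside the shell. These scatterers exchange multipole fields which the incident waves hardly excite, and their double scattering cancels the error. The surplus of multipoles makes the loss at each step smaller than any power of the error.

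The slab is the standard model of an ocean of constant depth. Far field patterns and inverse scattering in this setting were studied by Gilbert and Xu \cite{GX,Xu}, who pointed out that only the propagating modes reach a distant observer. The positive results use more data. Boundary measurements at one frequency determine the potential \cite{LU}, and near fields are used in the factorization method of \cite{AGL}. The propagating modes at all frequencies determine the sound speed in a strip \cite{ERY}. For multifrequency results in a three-dimensional slab, see \cite{CGZ}.

In the whole space, the scattering matrix at one frequency determines a bounded compactly supported potential \cite{No,SU,Bu}. The transparent potentials of \cite{GN} do not have compact support, and the exact cloaks of \cite{GLU,PSS} are singular and anisotropic. Bounded potentials give approximate cloaks \cite{GKLU}, and layered coatings can cancel finitely many scattering coefficients \cite{AKLL}.

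The closest earlier results are the constructions of invisible defects in tubular waveguides, see \cite{BN} and the survey \cite{Ch}, and of media invisible for finitely many directions \cite{BCN}. These solve finitely many scalar equations by a fixed point argument, as we do in Section 2. In a slab with $n\ge3$ the scattering matrix is infinite dimensional, and we know of no earlier example of a nonzero invisible potential with compact support. Two further ideas are borrowed. The use of oscillations with separated frequencies to produce a prescribed quadratic term goes back to Nash \cite{Na}. The approximation of point interactions by resonant wells is classical \cite{AGHH}; see \cite{CS} for a density theorem in the spirit of our Section 3.

Section 2 constructs a potential in a ball with a prescribed multipole matrix. The resonators are treated in Section 3 and the iteration in Section 4. The theorems are deduced in Section 5, and Appendix A contains the facts that we need about the direct problem.

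\section{Potentials with a prescribed multipole matrix}

Let $E_\kappa$ be the real part of the outgoing fundamental solution of $-\Delta-\kappa^2$ in $\R^n$, and put $E=E_k$. Then $E_{k\eta}(x)=\eta^{n-2}E(\eta x)$, and $|E_\kappa(x)|\le C|x|^{2-n}$ for $|x|\le4$, $\kappa\le1$.

Let $h_\alpha$ be real homogeneous harmonic polynomials, of degrees $m_\alpha$, forming an orthonormal basis of $L^2(S^{n-1})$. For $0<\kappa\le1$ the functions
\[
b_\alpha^\kappa(x)=h_\alpha(x)\psi_{m_\alpha}(\kappa^2x\cdot x),\qquad \psi_m(z)=\sum_{i\ge0}\frac{(-z/4)^i\,\Gamma(m+n/2)}{i!\,\Gamma(m+n/2+i)},
\]
solve $(\Delta+\kappa^2)b=0$. We have $1/2\le\psi_m\le1$ on $[0,1]$, and
\begin{equation}\label{eq_b}
|b^\kappa_\alpha(z)|\le C^{m_\alpha+1}|z|^{m_\alpha}e^{|z|},\quad z\in\C^n.
\end{equation}
On the real unit ball, $|b^\kappa_\alpha(x)|\le C(1+m_\alpha)^n|x|^{m_\alpha}$.

If $PU=0$ and $|U|\le1$ in $B(p,r)$, where $kr\le1$, then
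\begin{equation}\label{eq_exp}
U(x)=\sum_\alpha U_\alpha b_\alpha^{kr}\Big(\frac{x-p}{r}\Big),\qquad \sum_\alpha|U_\alpha|^2\le C.
\end{equation}
The coefficients with $m_\alpha\le N$ and the Taylor polynomial of $U$ of degree $N$ at $p$ determine each other. Moreover, $U$ extends holomorphically, with bound $C$, to a complex ball of radius $cr$.

We use the following standard consequence of the two constants theorem and the three circles theorem. Fix a convex domain in a complex Euclidean space and a compact subset $\mathcal K$. If $H$ is holomorphic and $|H|\le X$ in the domain, and $b\subset\mathcal K$ is a real ball of radius $\varrho\le1/2$, then
\begin{equation}\label{eq_small}
\sup_b|H|\ge X\Big(\sup_{\mathcal K}|H|/CX\Big)^{C\log(1/\varrho)}.
\end{equation}

Let $\cV_N$ be the Euclidean space of real symmetric matrices $(\tau_{\alpha\beta})$ with $m_\alpha,m_\beta\le N$. Its dimension $d$ is at most $N^C$. For a small real $w$ supported in the closed unit ball, define $\sT(w)\in\cV_N$ by
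\[
\sT(w)_{\alpha\beta}=\int w\,\big[(I+E_\kappa w)^{-1}b^\kappa_\alpha\big]\,b^\kappa_\beta\,dx,
\]
where $E_\kappa$ acts by convolution.

\begin{prop}\label{prop_local}
There are constants $N_0$ and $C_s$, $s\ge0$, depending only on $n$, with the following property. If $N\ge N_0$, $0<\kappa\le1$, $\tau\in\cV_N$ and $|\tau|\le\exp(-N\log^4N)$, then $\sT(w)=\tau$ for a real smooth $w$, supported in the closed unit ball, with $\|w\|_{C^s}\le C_se^{-N}$ for all $s$.
\end{prop}

\begin{proof}
Put $\Theta=\exp(N\log^2N)$ and omit the index $\kappa$. To $\lambda\in\cV_N$ we associate the kernel $\lambda(x,y)=\sum\lambda_{\alpha\beta}b_\alpha(x)b_\beta(y)$. The Neumann series gives
\begin{equation}\label{eq_born}
\sT(w)=\sL(w)-\sQ(w,w)+O(N^C\|w\|_{L^\infty}^3),
\end{equation}
where
\begin{align*}
\lambda\cdot\sL(w)&=\int w(x)\lambda(x,x)\,dx,\\
\lambda\cdot\sQ(w,w')&=\iint w(x)w'(y)\lambda(x,y)E_\kappa(x-y)\,dx\,dy.
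\end{align*}
For $\Lambda\ge0$, let $\cW_\Lambda$ be the set of real $w$, supported in the closed unit ball, with
\[
|\widehat w(\xi)|\le\exp\big(-\big||\xi|-\Lambda\big|^{1/2}\big).
\]
This set is convex, symmetric and invariant under $O(n)$, and its elements satisfy $\|w\|_{C^s}\le C_s(1+\Lambda)^{s+n}$. Below, $N^6\le\Lambda\le2d(d+1)N^6$.

Fix cutoff functions $0\le\chi_i\le1$ of Gevrey class $3/2$, equal to $1$ on the balls of radii $1/8$, $1/2$, $1$ and supported in the balls of radii $1/4$, $1$, $2$, for $i=1,2,3$ respectively. Let $\chi$ be one of them, or one of their derivatives of order at most two. If $H$ is holomorphic and bounded by $X$ in a fixed complex neighborhood of $\supp\chi$, then
\begin{equation}\label{eq_gev}
|\widehat{\chi H}(\xi)|\le CXe^{-2|\xi|^{1/2}}.
\end{equation}

\emph{Step 1. If $|\lambda|=1$, then $|\lambda\cdot\sQ(w,w)|\ge\sigma_1=\Theta^{-C}$ for some $w\in\cW_\Lambda$.} Set
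\[
h(x,y,\zeta)=\sum_{s\ge0}(\zeta\cdot\nabla_y)^s\lambda(x,y),\qquad \Phi(x,\zeta)=h(x,x,\zeta).
\]
By \eqref{eq_b} and Cauchy's estimate on discs of radius $s$, we have $|(\theta\cdot\nabla)^sb_\alpha(y)|\le C^N(4+s)^{N+1}$ for complex $|y|<4$, $|\theta|\le1$. Hence $h$ is holomorphic and bounded by $\exp(CN\log N)$ for $|x|,|y|<4$, $|\zeta|<1/2$.

Let $X_0$ be the supremum of $|\Phi|$ over complex $|x|\le1$, $|\zeta|\le1/4$. Cauchy's estimate in $\zeta$ gives $|(z\cdot\nabla_y)^s\lambda(x,y)|\le X_0(4|z|)^s$ at $y=x$. By Taylor's formula, $|\lambda(x,y)|\le e^8X_0$ on $S^{n-1}\times S^{n-1}$. The $L^2$ norm of $\lambda$ there is at least $1/4$, so $X_0\ge c$.

The set $\{2\xi/|\xi|^2:\Lambda\le|\xi|\le\Lambda+1\}$ contains a ball of radius $c\Lambda^{-2}$. Apply \eqref{eq_small} to $\Phi(x,-i\zeta)$, and use the upper bound for $\nabla_x\Phi$. We obtain $\xi\in\R^n$ with $\Lambda\le|\xi|\le\Lambda+1$ such that
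\[
\int\chi_1(x)|\Phi(x,\zeta)|^2dx\ge\Theta^{-C},\qquad \zeta=-2i\xi/|\xi|^2.
\]
Since $(\Delta_y+\kappa^2)h=0$ and $(1-\zeta\cdot\nabla_y)h=\lambda$, we have
\[
(-\Delta_y-\kappa^2)(e^{-i\xi\cdot y}h)=|\xi|^2e^{-i\xi\cdot y}\lambda(x,y).
\]
Multiply by $\chi_2(y)E_\kappa(x-y)$ and integrate. For $|x|\le1/4$, the terms with derivatives of $\chi_2$ are estimated by \eqref{eq_gev}, and we get
\[
\int\chi_2(y)e^{-i\xi\cdot y}\lambda(x,y)E_\kappa(x-y)\,dy=|\xi|^{-2}e^{-i\xi\cdot x}\Phi(x,\zeta)+O(\Theta^Ce^{-N^3}).
\]
Thus $|\lambda\cdot\sQ(\chi_1\overline\Phi e^{i\xi\cdot x},\chi_2e^{-i\xi\cdot y})|\ge\Theta^{-C}$. By \eqref{eq_gev}, the real and imaginary parts of both arguments belong to $\Theta^C\cW_\Lambda$. The claim follows by polarization.

\emph{Step 2. The convex hull of
\[
X_\Lambda=\{\sL(v)-\sQ(w,w):v\in\cW_0,\ w\in\cW_\Lambda\}
\]
contains the closed ball of radius $\sigma=\Theta^{-C}$ about $0$.} By separation, it suffices to bound $\sup_{X_\Lambda}\lambda\cdot(\,\cdot\,)$ from below for each unit $\lambda$. Take $w$ from Step 1, and let
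\[
\vartheta(O)=-\lambda\cdot\sQ(w\circ O,w\circ O),\quad O\in O(n).
\]
The group acts orthogonally on $\cV_N$, and $\sQ$ is equivariant. So $\vartheta$ belongs to a translation invariant space of functions of dimension at most $d$. This gives $\|\vartheta\|_{L^\infty}\le d\|\vartheta\|_{L^1}$ for the normalized Haar measure. If $\lambda^\natural$ is the average of $\lambda$ over the group, then $|\int\vartheta|\le N^C|\lambda^\natural|$, and therefore
\[
\max\vartheta\ge\tfrac12\Big(\|\vartheta\|_{L^1}+\int\vartheta\Big)\ge\tfrac12\big(\sigma_1/d-N^C|\lambda^\natural|\big).
\]
This gives the desired bound, with $v=0$, unless $|\lambda^\natural|\ge\sigma_1/(2dN^C)$.

In the remaining case we use the linear term. By Schur's lemma,
\[
\lambda^\natural(x,x)=\sum_{m\le N}t_m|x|^{2m}\psi_m(\kappa^2|x|^2)^2,\qquad \max|t_m|\ge N^{-C}|\lambda^\natural|.
\]
The Taylor coefficients of $\psi_m^2$ have modulus at most $1$, and $\psi_m(0)=1$. Solving a triangular system, we see that some Taylor coefficient of $\lambda^\natural(x,x)$ has modulus at least $C^{-N}|\lambda^\natural|$. By \eqref{eq_b} and \eqref{eq_small}, $|\lambda^\natural(x,x)|\ge\Theta^{-C}$ at some point with $|x|\le1/16$. The same then holds for $\lambda(x,x)$, of which $\lambda^\natural(x,x)$ is the spherical mean. It now suffices to take $w=0$ and $v=\Theta^{-C}\chi_1(x)\lambda(x,x)$.

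\emph{Step 3.} We use the colorful Carath\'eodory theorem \cite{Ba}: if a point of $\R^d$ lies in the convex hull of each of $d+1$ sets, then it is a convex combination of $d+1$ points, one from each set.

Let $\Lambda_i=iN^6$, $1\le i\le2d(d+1)$, and let $\mathbf e_1,\dots,\mathbf e_d$ be an orthonormal basis of $\cV_N$. Split the indices into $2d$ groups of $d+1$, one for each vector $\pm\mathbf e_\nu$. We obtain $v_i\in\cW_0$, $w_i\in\cW_{\Lambda_i}$ and $t_i\in[0,1]$ such that the sum of $t_i(\sL(v_i)-\sQ(w_i,w_i))$ over the group of $\pm\mathbf e_\nu$ is $\pm\sigma\mathbf e_\nu$. For $y\in\cV_N$, $|y|\le1$, and $i$ in this group, put $y_i=t_i\max(\pm y\cdot\mathbf e_\nu,0)$. Define
\[
w(y)=a\sum_i\sqrt{y_i}\,w_i+a^2\sum_iy_iv_i,\qquad a=\exp(-N\log^3N).
\]
Applying \eqref{eq_gev} to $\chi_3b_\alpha$, we get
\[
|\widehat{w_ib_\alpha}(\xi)|\le\Theta^C\exp\big(-\big||\xi|-\Lambda_i\big|^{1/2}\big).
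\]
The restriction of $E_\kappa$ to $|x|\le2$ has a uniformly bounded Fourier transform. By Parseval's formula, $\sL(w_i)$ and $\sQ(w_i,w_{i'})$, $i\ne i'$, are therefore $O(\Theta^Ce^{-N^3/2})$. It follows from \eqref{eq_born} that, for large $N$,
\[
|\sT(w(y))-a^2\sigma y|\le\Theta^C(a^3+e^{-N^3/2})\le a^2\sigma/2.
\]
Also $|\tau|\le a^2\sigma/2$. Hence $y\mapsto y-(\sT(w(y))-\tau)/(a^2\sigma)$ maps the closed unit ball continuously into itself, and it has a fixed point by Brouwer's theorem. Finally, $\|w(y)\|_{C^s}\le C_saN^{C(s+1)}\le C_s'e^{-N}$.
\end{proof}

\section{Approximation by small resonators}

\subsection{The real Green function}

Fix $t\in\R$, to be chosen in Section 5, and set $G_0=\Re G^++tF^*F$. This operator has a real symmetric kernel
\[
G_0(x,y)=\sum_{l\ge1}e_l(x'-y')\varphi_l(x_n)\varphi_l(y_n),
\]
where $e_l$ is a real radial fundamental solution of $-\Delta_{x'}+\mu_l-k^2$. On bounded sets, $|G_0(x,y)|\le C|x-y|^{2-n}$, see Appendix A. In Sections 3 and 4 all functions are real, and a \emph{form} is a symmetric bilinear form. Solutions of $Pu=0$ which satisfy the boundary conditions will be extended by odd or even reflection in the boundary hyperplanes.

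Call a potential $q$ \emph{regular} if $I+G_0q$ is invertible on $L^2(\Sigma_\rho)$ for some, and hence every, $\rho$ such that $q$ vanishes outside $\Sigma_\rho$. In this case put
\[
u^q=(I+G_0q)^{-1}u,\quad G_q=(I+G_0q)^{-1}G_0,\quad T_q(u,v)=\int qu^qv\,dx.
\]
Both $G_q$ and $T_q$ are symmetric. Since $I+G_0(q+w)=(I+G_0q)(I+G_qw)$, the potential $q+w$ is regular exactly when $I+G_qw$ is invertible. Then $u^{q+w}=(I+G_qw)^{-1}u^q$ and $G_{q+w}=(I+G_qw)^{-1}G_q$. Moreover,
\begin{equation}\label{eq_add}
T_{q+w}(u,v)=T_q(u,v)+T^q_w(u^q,v^q),
\end{equation}
where $T^q_w(U,V)=\int w[(I+G_qw)^{-1}U]V\,dx$. To check \eqref{eq_add}, insert $v=v^q+G_0qv^q$ in the left hand side and use $G_0(q+w)u^{q+w}=u-u^{q+w}$. The same computation with $G_q$ in place of $G_0$ gives
\begin{equation}\label{eq_add2}
T^q_{w+w'}(U,V)=T^q_w(U,V)+T^{q+w}_{w'}(\tilde U,\tilde V),
\end{equation}
where $\tilde U(x)=U(x)-T_w^q(U,G_q(\cdot,x))$, and similarly for $\tilde V$.

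\subsection{Forms of rank one}

For a real polynomial $f$, write $f_p(U)=(f(\p)U)(p)$. For a ball $B$, let $\|\cdot\|_B$ be the norm of forms on the space of bounded solutions of $PU=0$ in $B$, equipped with the supremum norm.

\begin{prop}\label{prop_rank}
Let $q$ be regular, and let $B\subset\subset\Sigma\setminus\supp q$ be a ball with center $p$. For every real polynomial $f$ and $s\in\R$, the form $sf_p\otimes f_p$ is a limit in $\|\cdot\|_B$ of forms $T^q_w$, with $w\in C_0^\infty(B)$, $w\le0$ and $q+w$ regular.
\end{prop}

\begin{proof}
Call $f$ realizable if the assertion holds for all $q$, $B$ and $s$. We first show that $1$ is realizable, and may assume that $s\ne0$.

Fix a nonzero smooth $v\ge0$ with compact support in the unit ball. The self-adjoint operator $K_\eta$ with kernel
\[
\eta^{n-2}v(x)G_q(p+\eta x,p+\eta y)v(y)
\]
converges in norm, as $\eta\to0$, to the operator $K_0$ with kernel $c_nv(x)|x-y|^{2-n}v(y)$. The largest eigenvalue of $K_0$ is positive and simple, and its normalized eigenfunction $\phi$ satisfies $(\phi,v)\ne0$. Let $\beta_\eta$ be the largest eigenvalue of $K_\eta$. Put
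\[
\beta=\beta_\eta-\eta^{n-2}(\phi,v)^2/s,\qquad w(x)=-\beta^{-1}\eta^{-2}v((x-p)/\eta)^2.
\]
For small $\eta$, we have $w\le0$, the potential $q+w$ is regular, and
\[
T^q_w(U,V)=-\eta^{n-2}\big((\beta-K_\eta)^{-1}vU(p+\eta\,\cdot),vV(p+\eta\,\cdot)\big).
\]
The largest eigenvalue contributes $sU(p)V(p)+o(1)$, and the rest of the spectrum contributes $O(\eta^{n-2})$.

Polynomials divisible by $X\cdot X+k^2$ vanish on solutions, and so are realizable. Let $f$ and $f'$ be realizable and not divisible by this irreducible polynomial. Then $f(-X)f'(X)$ is congruent to a nonzero harmonic polynomial. Let $h$ be its homogeneous part of highest degree $m$. For $p'=p+\varrho\theta$, $|\theta|=1$, set
\[
z=f'(\p_x)f(\p_y)G_q(x,y)\big|_{x=p',\,y=p}=\big(f(-\p)f'(\p)E\big)(\varrho\theta)+O(1).
\]
By Hobson's formula $h(\p)E=h(x)(r^{-1}\p_r)^mE$, $r=|x|$, we have $|z|\to\infty$ as $\varrho\to0$, provided that $h(\theta)\ne0$.

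Realize first $z^{-1}f_p\otimes f_p$ in a small ball about $p$. Then, for the new background, realize $s'f'_{p'}\otimes f'_{p'}$ in a disjoint ball about $p'$. By \eqref{eq_add2},
\[
z^{-1}f_p\otimes f_p+s'(f'_{p'}-f_p)\otimes(f'_{p'}-f_p)
\]
is a limit in $\|\cdot\|_B$ of forms of the required type. Letting $\varrho\to0$ with $s'=s$, we see that $f'-f$ is realizable. Letting $\varrho\to0$ with $f'=f$ and $s'=s/\varrho^2$, we see that $(\theta\cdot X)f$ is realizable for a dense set of $\theta$. Thus the realizable polynomials form a linear space which contains $1$ and is stable under multiplication by the variables.
\end{proof}

\subsection{A density result}

For $R_1>0$, let $\cH\subset L^2(\Sigma_{R_1})$ be the closed subspace of solutions of $Pu=0$ which satisfy the boundary conditions on the two hyperplanes. By reflection and interior estimates, the restriction $\cH\to L^2(\Sigma_\rho)$ is compact for $\rho<R_1$.

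\begin{prop}\label{prop_dense}
Let $q_0$ be a potential vanishing outside $\Sigma_R$, $R<R_1$, and let $T_*$ be a compact form on $\cH$. Then $T_*$ is a norm limit of forms $T_{q_0+w}$, with $w\in C_0^\infty(\Sigma_{R_1}\setminus\overline{\Sigma_R})$, $w\le0$ and $q_0+w$ regular.
\end{prop}

\begin{proof}
Take a nonzero smooth $\chi\ge0$ supported in a small ball in $\Sigma_{R_1}\setminus\overline{\Sigma_R}$. We claim that $q=q_0-s\chi$ is regular for small $s>0$. Otherwise there are $s_i\downarrow0$ and unit vectors $v_i=-G_0(q_0-s_i\chi)v_i$ in $L^2(\Sigma_{R_1})$. By compactness, a subsequence converges to a unit vector $v=-G_0q_0v$. The symmetry of $G_0$ gives $s_i\int\chi vv_i=0$, so $\int\chi v^2=0$. This contradicts unique continuation for $P+q_0$.

The form $T_*-T_q$ is compact, so it is a limit of finite sums of forms $\pm\ell\otimes\ell$, $\ell\in\cH^*$. It therefore suffices to add one such form, up to a small error, to a given regular $q$, using a small ball with center $p$ disjoint from $\supp q$. By \eqref{eq_add} and Proposition \ref{prop_rank}, this is possible when $\ell(u)=f_p(u^q)$.

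These functionals form a dense subspace of $\cH^*$. Indeed, if they all annihilate $u$, then $u^q=0$ near $p$ by analyticity. Hence $u^q=0$ in $\Sigma_{R_1}$ by unique continuation, and $u=u^q+G_0qu^q=0$.
\end{proof}

\section{Exact correction in a thin shell}

\begin{prop}\label{prop_exact}
Let $R_1<R_2<R_3$, $s\in\mathbb N$ and $\gamma>0$, and let $T_*$ be a bounded form on $\cH$. There is $\gamma'>0$ with the following property. If $q_1$ is a regular potential vanishing outside $\Sigma_{R_1}$, and $\|T_{q_1}-T_*\|\le\gamma'$, then there is $W\in C_0^\infty(\R^n)$ with
\[
\supp W\subset\{x\in\overline\Sigma:R_2\le|x'|\le R_3\},\qquad \|W\|_{C^s}\le\gamma,
\]
such that $q_1+W$ is regular and $T_{q_1+W}=T_*$ on the real waves $F^*g$.
\end{prop}

It is essential that $\gamma'$ does not depend on $\|q_1\|_{L^\infty}$. The proof occupies this section.

\subsection{Uniform bounds and the inductive step}

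We may assume that $\|T_{q_1}\|\le\|T_*\|+1$. Let $\cP_\rho$ be the space of bounded solutions of $Pu=0$ in $\Sigma_\rho$ of the form $\sum_{l\le l_0}u_l(x')\varphi_l(x_n)$. We write $\|\cdot\|_\rho$ for the supremum norm on $\cP_\rho$, and also for the norm of forms on $\cP_\rho$.

For $x,y$ in $Y=\{x\in\Sigma:R_2\le|x'|\le R_3+2\}$, the functions $G_0(\cdot,x)$ are bounded in $\cH$, and
\begin{align*}
u^{q_1}(x)&=u(x)-T_{q_1}(u,G_0(\cdot,x)),\\
G_{q_1}(x,y)&=G_0(x,y)-T_{q_1}(G_0(\cdot,x),G_0(\cdot,y)).
\end{align*}
The Neumann series for $(I+G_{q_1}W)^{-1}$ now gives $c_0>0$ and $C$, independent of $q_1$, with the following property. If $W$ vanishes outside $Y\cap\Sigma_\rho$, $R_2\le\rho\le R_3$, and $\|W\|_{L^\infty}\le c_0$, then $q=q_1+W$ is regular and
\begin{equation}\label{eq_unif}
|G_q(x,y)|\le C|x-y|^{2-n},\quad x,y\in Y;\qquad \sup_{Y\cap\Sigma_{\rho'}}|u^q|\le C\|u\|_{\rho'},
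\end{equation}
where $\rho'\ge\rho$ and $u\in\cP_{\rho'}$.

Let $M\ge2$ be an integer, to be fixed below. For a large integer $j$ put
\[
\delta=j^{-2},\qquad \e=\e_j=\exp(-j^{M+1}),\qquad D=4Mj^M.
\]
Constants $C$ are independent of $j$, $M$, $\rho$, $W$ and $q_1$. The threshold for $j$ and the terms $o(1)$ may depend on $M$, but not on $\rho$, $W$ or $q_1$. Note that $C^D$, $j^C$ and $e^{D\sqrt j}$ are all $\e^{-o(1)}$.

\begin{prop}\label{prop_step}
For a suitable $M$ and all large $j$ the following holds. Let $q=q_1+W$ be as above, with $\rho+4\delta\le R_3$ and $\|T_q-T_*\|_\rho\le\e_j$. Then there is $w\in C_0^\infty(\Sigma_{\rho+2\delta}\setminus\overline{\Sigma_\rho})$ such that
\[
\|T_{q+w}-T_*\|_{\rho+4\delta}\le\e_{j+1},\qquad \|w\|_{L^\infty}\le c_0,
\]
and $\|w\|_{C^s}\le C_se^{-j}$ for every $s$.
\end{prop}

To deduce Proposition \ref{prop_exact}, choose $j_0$ so large that Proposition \ref{prop_step} applies for $j\ge j_0$, and
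\[
\sum_{j\ge j_0}4j^{-2}\le R_3-R_2,\qquad \sum_{j\ge j_0}C_se^{-j}\le\gamma.
\]
Choose $\gamma'\le1$ so that $\|T_{q_1}-T_*\|_{R_2}\le\e_{j_0}$, and iterate, starting with $W=0$ and $\rho=R_2$. The corrections have disjoint supports, so their partial sums remain bounded by $c_0$. The sum $W$ converges in $C^\infty$, and $q_1+W$ is regular. By \eqref{eq_add} and the Neumann series, the forms converge to $T_{q_1+W}$ on the waves $F^*g$. As $\e_j\to0$, they also converge to $T_*$.

It remains to prove Proposition \ref{prop_step}.

\subsection{Propagating waves have few degrees of freedom}

Divide the cylinder $\{x\in\Sigma:|x'|=\rho+\delta\}$ into at most $j^C$ cells $\omega_p$ of diameter at most $c_1\delta$. Each cell is the product of a subset of the sphere and an interval, and has a marked point $p$. We arrange that, with $r=c_2\delta$, the balls $B(p,8r)$ are disjoint and contained in $\Sigma\cap\{\rho+\delta/2<|x'|<\rho+3\delta/2\}$. Here $c_1,c_2>0$ are small constants. Let $J_p^N$ denote the Taylor polynomial of degree $N$ at $p$.

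\begin{prop}\label{prop_thin}
For every $N\ge1$ there are linear maps $\Pi_p$, of rank at most $CN^{n-2}$, from the polynomials of degree at most $N$ to $\cP_\rho$, such that
\[
\Big\|u-\sum_p\Pi_pJ_p^Nu^q\Big\|_\rho\le j^C2^{-N}\|u\|_{\rho+2\delta},\quad u\in\cP_{\rho+2\delta}.
\]
Moreover, $\|\Pi_pf\|_\rho\le j^C\sup_{\omega_p}(|f|+|\nabla f|)$. The same holds for $q=0$.
\end{prop}

\begin{proof}
Let $\nu=(y'/|y'|,0)$, and define
\[
\Pi_pf(x)=\sum_{l\le l_0}\varphi_l(x_n)\int_{\omega_p}\varphi_l(y_n)\big[e_l(x'-y')\p_\nu f-f\,\p_{\nu}e_l(x'-y')\big]dS(y).
\]
The bound for $\Pi_p f$ is clear. After integration in $y_n$, this expression depends on $f$ only through the restrictions to a sphere in $\R^{n-1}$ of $2l_0$ polynomials of degree at most $N$. This gives the bound on the rank.

By Green's formula, $\sum_p\Pi_pu=u$. The $l$th mode of $u-u^q=G_0(qu^q)$ is a superposition of the functions $e_l(\cdot-z')$, $|z'|\le\rho$. Green's formula for such a function gives $e_l(x'-z')-e_l(z'-x')=0$. Hence $\sum_p\Pi_pu^q=u$.

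After reflection, $u^q$ solves $Pu^q=0$ in $B(p,\delta)$, where it is bounded by \eqref{eq_unif}. If $c_1$ is small, the holomorphic extension shows that $u^q-J_p^Nu^q$ and its gradient are $O(j^C2^{-N}\|u\|_{\rho+2\delta})$ on $\omega_p$.
\end{proof}

Apply this with $q=0$, with $\rho+2\delta$ in place of $\rho$, and with $N=4j^{M+1}$. We get a subspace $\mathcal Y\subset\cP_{\rho+2\delta}$ such that
\begin{equation}\label{eq_Y}
\dim\mathcal Y\le j^{C+(M+1)(n-2)},\qquad \inf_{y\in\mathcal Y}\|u-y\|_{\rho+2\delta}\le\e^2\|u\|_{\rho+4\delta}
\end{equation}
for all $u\in\cP_{\rho+4\delta}$.

\subsection{Interaction of multipoles}

Let $B_p=B(p,r)$, and let $\cB$ be the space of bounded solutions of $PU=0$ on $\bigcup B_p$, with the supremum norm. Let $\cM_p\subset\cB^*$ be the span of the coefficient functionals $U\mapsto U_\alpha$, $m_\alpha\le D$, of the expansion \eqref{eq_exp} in $B_p$. We declare these functionals orthonormal. A unit vector of $\cM_p$ has norm at most $C$ in $\cB^*$.

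Define the kernel $\cG(x,y)$ to be $G_q(x,y)$ if $x$ and $y$ lie in different balls $B_p$, and $G_q(x,y)-E(x-y)$ if they lie in the same ball. It is symmetric and solves the equation in each variable. By \eqref{eq_unif}, and the maximum principle for $P$ in the small balls $B(p,4r)$, we have $|\cG|\le j^C$. For distributions $f,f'$ with compact support in $\bigcup B_p$, put
\[
\cG f(x)=f(\cG(x,\cdot)),\qquad \cG(f,f')=f'(\cG f).
\]
Then $\|\cG f\|_{\cB}\le j^C\|f\|_{\cB^*}$.

\begin{prop}\label{prop_relay}
Given $C_0$, there is $M$ such that the following holds for large $j$. If $p\ne p'$, and $X\subset\cM_p$, $X'\subset\cM_{p'}$ are subspaces of codimension at most $j^{C_0+(M+1)(n-2)}$, then $\cG(f,f')\ge2^{-D}$ for some unit vectors $f\in X$ and $f'\in X'$.
\end{prop}

\begin{proof}
The number of $\alpha$ with $m_\alpha\le D_1$ is at least $cD_1^{n-1}$. It exceeds the sum of the two codimensions for some
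\[
D_1\le j^{C+C_0+(M+1)(n-2)/(n-1)}.
\]
Hence, for any prescribed constant $C_1$, a large $M$ gives $j^{C_1}D_1=o(D)$.

For $f\in\cM_p$, let $H(x)=f(G_q(x,\cdot))$, and regard the vector $\mathbf H=(H_\alpha)_{m_\alpha\le D}$ of its coefficients in $B_{p'}$ as an element of $\cM_{p'}$. Counting dimensions, we find a unit vector $f\in X$, involving only indices with $m_\alpha\le D_1$, such that $\mathbf H\in X'$. It suffices to prove that $|\mathbf H|\ge2^{-D}$, since we can then take $f'=\mathbf H/|\mathbf H|$.

Let $\Omega$ be the set $\{x\in\R^n:\rho+\delta/2<|x'|<R_3+2\}$, with the closed balls of radius $2r$ about $p$ and its mirror images removed. After reflection, $PH=0$ and $|H|\le j^C$ in $\Omega$, by \eqref{eq_unif}.

For $U=\sum f_\alpha b_\alpha^{kr}((x-p)/r)$, Green's formula gives
\[
1=f(U)=\int_{|x-p|=4r}(H\p_\nu U-U\p_\nu H)\,dS.
\]
By \eqref{eq_b} and interior estimates, $|H(x_0)|\ge C^{-D_1}$ at some point with $3r\le|x_0-p|\le5r$.

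We can join $B(p',r/4)$ to $x_0$ by a chain of at most $C\log j$ overlapping balls, with comparable consecutive radii, whose fourfold dilates lie in $\Omega$. To do so, move radially outward from $p'$ to distance $1$, doubling the radii along the way, go around the cylinder, and return radially towards $p$. Iterating the three spheres inequality along this chain, see \cite{ARRV}, we obtain
\[
\sup_{B(p',r/4)}|H|\ge\exp(-j^{C_1}D_1)=e^{-o(D)},
\]
where $C_1$ does not depend on $M$. On this ball, the terms with $m_\alpha>D$ in \eqref{eq_exp} contribute at most $j^C3^{-D}$, and the others at most $D^C|\mathbf H|$. Hence $|\mathbf H|\ge2^{-D}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_step}}

Put $Z=T_q-T_*$. Let $u,v\in\cP_{\rho+4\delta}$ have norm at most $1$, and let $U,V\in\cB$ be the restrictions of $u^q,v^q$. Their norms are at most $C$. None of the choices below depends on $u$ or $v$.

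\emph{Step 1. Decomposition of the error.} Take $N=D$ in Proposition \ref{prop_thin}. The bilinear map
\[
(U,V)\mapsto Z(\Pi_pJ_p^DU,\Pi_{p'}J_{p'}^DV)
\]
is an element of $\cM_p\otimes\cM_{p'}$, of rank at most $CD^{n-2}$ and norm at most $\e j^CC^D=\e^{1-o(1)}$. Denote it by $Z_p$ when $p=p'$, and take its singular value decomposition when $p\ne p'$. We get
\begin{equation}\label{eq_Z}
Z(u,v)=\sum_pZ_p(U,V)+\sum_{i=1}^{i_0}z_i\big(a_i(U)a_i'(V)+a_i'(U)a_i(V)\big)+O(\e j^C2^{-D}).
\end{equation}
Here $a_i\in\cM_{p_i}$ and $a_i'\in\cM_{p_i'}$ are unit vectors, $p_i\ne p_i'$, $|z_i|\le\e^{1-o(1)}$, and $i_0\le j^CD^{n-2}$.

\emph{Step 2. Choice of multipoles.} By \eqref{eq_Y}, $\dim\mathcal Y+2i_0\le j^{C_0+(M+1)(n-2)}$ for large $j$, with $C_0$ independent of $M$. Fix $M$ as in Proposition \ref{prop_relay}. By that proposition we can choose, successively for $i=1,\dots,i_0$, unit vectors $f_i\in\cM_{p_i}$ and $f_i'\in\cM_{p_i'}$ such that:
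\begin{itemize}
\item both annihilate $y^q$ for all $y\in\mathcal Y$;
\item both are $\cG$-orthogonal to all $f_h$ and $f_h'$ with $h<i$;
\item $\cG(f_i,f_i')\ge2^{-D}$.
\end{itemize}
By \eqref{eq_Y} and \eqref{eq_unif}, $f_i$ and $f_i'$ take values $O(\e^2)$ on $U$ and $V$.

Set $s_0=\e^{1/2}$ and $s_i=z_i/(s_0\cG(f_i,f_i'))$. Define $\theta=\theta'+\theta''$ by
\begin{align*}
\theta'&=\sum_i\Big(s_0(a_i\otimes f_i+f_i\otimes a_i)+s_i(a_i'\otimes f_i'+f_i'\otimes a_i')\Big),\\
\theta''&=-\sum_pZ_p+\sum_i\Big(s_0^2\,\cG(f_i,f_i)\,a_i\otimes a_i+s_i^2\,\cG(f_i',f_i')\,a_i'\otimes a_i'\Big).
\end{align*}
We have $\|\theta'\|\le\e^{1/2-o(1)}$ and $\|\theta''\|\le\e^{1-o(1)}$. The form $\theta$ is local: $\theta=\sum_p\theta_p$, with symmetric $\theta_p\in\cM_p\otimes\cM_p$.

Regard forms as maps $\cB\to\cB^*$. Then $\theta'(U,V)=O(\e^2)$ and
\[
\theta'U=\sum_i\big(s_0a_i(U)f_i+s_ia_i'(U)f_i'\big)+O(\e^2).
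\]
By the orthogonality relations, $\cG(\theta'U,\theta'V)$ equals, up to $O(\e^2)$, the second sum in \eqref{eq_Z} plus the value at $(U,V)$ of the second sum in $\theta''$. Therefore
\begin{equation}\label{eq_theta}
\theta(U,V)-\cG(\theta U,\theta V)=-Z(u,v)+O(\e j^C2^{-D}+\e^{3/2-o(1)}).
\end{equation}

\emph{Step 3. Realization by a potential.} Let $\eta=re^{-\sqrt j}$ and $N=\lceil3j^{M+1/2}\rceil$. An element of $\cB$ has the expansion
\[
U(p+\eta x)=\sum_\alpha U_\alpha e^{-m_\alpha\sqrt j}\,b_\alpha^{k\eta}(x).
\]
For $|x|\le1$, the terms with $m_\alpha>N$ contribute $O(\e^{3-o(1)}\|U\|_{\cB})$. Define $\tau_p\in\cV_N$ by
\[
(\tau_p)_{\alpha\beta}=\eta^{2-n}e^{(m_\alpha+m_\beta)\sqrt j}(\theta_p)_{\alpha\beta},\quad m_\alpha,m_\beta\le D,
\]
the other entries being zero. Since $N\log^4N=o(j^{M+1})$, we have
\[
|\tau_p|\le\e^{1/2-o(1)}\le\exp(-N\log^4N).
\]
Proposition \ref{prop_local}, with $\kappa=k\eta$, gives $\tilde w_p$ with $\sT(\tilde w_p)=\tau_p$. Put
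\[
w_p(x)=\eta^{-2}\tilde w_p((x-p)/\eta),\qquad w=\sum_pw_p.
\]
Then $\|w\|_{C^s}\le C_s\eta^{-2-s}e^{-N}\le C_s'e^{-j}$. For large $j$ we have $\|W+w\|_{L^\infty}\le c_0$, so $q+w$ is regular. By scaling, the form
\[
\Xi(U,V)=\sum_p\int w_p\big[(I+Ew_p)^{-1}U\big]V\,dx
\]
on $\cB$ satisfies $\|\Xi-\theta\|\le\e^2$.

Solve $\tilde U+\cG\Xi\tilde U=U$ in $\cB$ by a Neumann series. On $B_p$, the density $\phi=\Xi\tilde U$ satisfies $\phi=w_p(\tilde U-E(\phi|_{B_p}))$. By the definition of $\cG$, this says that $\phi=w(U-G_q\phi)$. Hence $\phi=w(I+G_qw)^{-1}U$, and
\begin{align*}
T^q_w(U,V)=\Xi(\tilde U,V)&=\Xi(U,V)-\cG(\Xi U,\Xi V)+O(j^C\|\Xi\|^3)\\
&=\theta(U,V)-\cG(\theta U,\theta V)+O(\e^{3/2-o(1)}).
\end{align*}
Together with \eqref{eq_add} and \eqref{eq_theta}, this gives
\[
\|T_{q+w}-T_*\|_{\rho+4\delta}\le\e j^C2^{-D}+\e^{3/2-o(1)}.
\]
For large $j$, we have $\e_{j+1}\ge\e\exp(-(M+2)j^M)$, and $4M\log2>M+2$. The right hand side is thus at most $\e_{j+1}$. This proves Proposition \ref{prop_step}, and with it Proposition \ref{prop_exact}. \qed

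\section{Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

For regular $q$, define the self-adjoint operator $K_q=Fq(I+G_0q)^{-1}F^*$ on $\mathfrak h$. Since $G^+=G_0+(i-t)F^*F$, the total field satisfies
\[
(I+G_0q)U=F^*\big(g-(i-t)A_qg\big).
\]
Hence $A_q=K_q(I-(i-t)A_q)$, that is,
\begin{equation}\label{eq_cayley}
A_q=(I+(i-t)K_q)^{-1}K_q.
\end{equation}
The inverse exists because $K_q$ is compact and self-adjoint. If $g=\cC g$ and $h=\cC h$, then $(K_qg,h)=T_q(F^*g,F^*h)$. Such vectors span $\mathfrak h$ over $\C$, so the values of $T_q$ on the real waves $F^*g$ determine $S_q$.

Fix $R<R_1<R_2<R_3<R'$.

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

The necessity of (i), (ii) and (iii)$_R$ is Proposition \ref{prop_direct}. Conversely, let $S=I-2iA$ satisfy these conditions. Then $A$ is compact and normal, and its nonzero eigenvalues $a$ satisfy $\Im(1/a)=1$. Choose $t\in\R$ so that none of the real numbers $1/a-i+t$ vanishes. The operator
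\[
K=A(I-(i-t)A)^{-1}=A+(i-t)A(I-(i-t)A)^{-1}A
\]
is then normal with real eigenvalues, and so is self-adjoint. By (ii), $K=K^*=\cC K\cC$. The second expression shows that $K$ satisfies the bound (iii)$_R$.

It follows that $T_*(F^*g,F^*h)=(Kg,h)$ defines a real form on the real waves, bounded in $L^2(\Sigma_R)$. Extend it to a bounded form on $L^2(\Sigma_R)$ by continuity and orthogonal projection. Composing with the restriction from $\cH$, we obtain a compact form $T_*$ on $\cH$.

Take $\gamma'$ from Proposition \ref{prop_exact}, with $s=0$. By Proposition \ref{prop_dense}, there is $w_1\le0$ in $C_0^\infty(\Sigma_{R_1}\setminus\overline{\Sigma_R})$ such that $q_1=q_0+w_1$ is regular and $\|T_{q_1}-T_*\|\le\gamma'$. Proposition \ref{prop_exact} gives $W$ with $K_{q_1+W}=K$. By \eqref{eq_cayley}, $A_{q_1+W}=A$. The function $w=w_1+W$ satisfies \eqref{eq_w}, which proves Theorem \ref{thm2}. Theorem \ref{thm1} is the case $S=S_{q_*}$. \qed

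\subsection{Proof of Theorem \ref{thm3}}

By Proposition \ref{prop_direct}, the operator $I+(\Re G^++tF^*F)q_*$ is invertible for $t=i$. By the analytic Fredholm theorem, it is invertible for some real $t$, and for this choice $q_*$ is regular. If $\|q_0-q_*\|_{L^\infty}$ is small, then $q_0$ is regular and $T_{q_0}$ is close to $T_{q_*}$ on $\cH$. We apply Proposition \ref{prop_exact} with $q_1=q_0$ and $T_*=T_{q_*}$, and use \eqref{eq_cayley}. For the last assertion, take $q_*=0$ and a small nonzero $q_0\in C_0^\infty(\Sigma_R)$. \qed

\appendix

\section{The direct problem in an infinite slab}

The outgoing Green operator has the kernel
\[
G^+(x,y)=\sum_{l\ge1}e_l^+(x'-y')\varphi_l(x_n)\varphi_l(y_n).
\]
Here $e_l^+$ is the outgoing fundamental solution of $-\Delta_{x'}+\mu_l-k^2$ if $l\le l_0$, and the decaying one if $l>l_0$. Thus $G^+f$ is the solution of $Pu=f$ whose propagating modes satisfy the Sommerfeld condition and whose other modes decay, see \cite{AGL} and \cite[Appendix A]{KLU}. The identity $\Im G^+=F^*F$ follows from
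\[
\Im e_l^+(x')=c_l^2\int_{S^{n-2}}e^{ik_l\theta\cdot x'}d\theta,\quad l\le l_0.
\]

After reflection, $PG^+(\cdot,y)$ is a sum of masses $\pm1$ at $y$ and its mirror images. On a bounded set, $G^+$ therefore differs by a smooth kernel from a finite signed sum of translates of $E$. In particular $|G^+(x,y)|\le C|x-y|^{2-n}$ on bounded subsets of $\Sigma$, and $G^+$ is compact on $L^2(\Sigma_R)$. The same holds for $G_0$.

\begin{prop}\label{prop_direct}
Let $q$ be a potential vanishing outside $\Sigma_R$. Then $A_q$ is well defined, and $S_q$ satisfies \emph{(i)}, \emph{(ii)} and \emph{(iii)}$_R$. If $k^2$ is not an eigenvalue of $-\Delta+q$, then $I+G^+q$ is invertible on $L^2(\Sigma_R)$.
\end{prop}

\begin{proof}
Let $v=-G^+qv$. Taking the imaginary part of $\int q|v|^2=-(G^+qv,qv)$, we get $F(qv)=0$. So the Fourier transform of the $l$th mode of $qv$ vanishes on the sphere $|\xi'|=k_l$ for $l\le l_0$, and therefore $v\in L^2(\Sigma)$. This proves the last assertion, by the Fredholm alternative.

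In general, the kernel of the transpose $I+qG^+$ consists of the functions $qv$ with $v$ as above. They satisfy $\int qv\,F^*g=(F(qv),\cC g)=0$. Hence the equation $(I+G^+q)U_g=F^*g$ has a solution with $\|U_g\|_{L^2(\Sigma_R)}\le C\|F^*g\|_{L^2(\Sigma_R)}$, and $F(qU_g)$ does not depend on its choice. This gives (iii)$_R$.

The expression
\[
\int qU_gF^*h=\int qU_gU_h+\int qU_g\,G^+(qU_h)
\]
is symmetric in $g$ and $h$, which gives (ii). Finally, $(A_qg,g)=\int q|U_g|^2+(qU_g,G^+qU_g)$, so that $\Im(A_qg,g)=-\|A_qg\|^2$. Thus $S_q$ is an isometry. Since $A_q$ is compact, $S_q$ is unitary.
\end{proof}

\end{document}
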